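\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\Nm}{\mathrm N}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\diag}{\operatorname{diag}}
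\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}

\title[Central $L$-values of Hilbert modular forms]{Nonvanishing of almost all central $L$-values of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F67; Secondary 11F41, 11F33, 22E50}

\begin{abstract}
Let $F$ be a totally real field of degree $d$ and let $\pi$ be a Hilbert newform over $F$ with trivial central character. If the root number of $\pi$ is $-1$ then $L(1/2,\pi)=0$. It is conjectured that, in a family, the converse fails only for a set of density zero. In this paper, we prove this for every $F$ and every fixed level as the weight grows. In parallel weight $k$ the number of exceptions is $O(k^{d-1})$, and the exponent is sharp for real quadratic fields. We also prove the conjecture, with a square root saving, for fixed weight and level growing through the powers of a prime above a completely split $p\geq5$.
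\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $F$ be a totally real field of degree $d$, let $\n$ be a nonzero ideal of $\mathcal O_F$, and let $k=(k_v)_{v\mid\infty}$ be a tuple of positive even integers. By a newform of weight $k$ and level $\n$ we mean a cuspidal automorphic representation $\pi$ of $\PGL_2(\mathbb A_F)$ of conductor $\n$ such that $\pi_v$ is the discrete series of weight $k_v$ for each $v\mid\infty$. We denote the set of these by $\cF(k,\n)$. For fixed $\n$, its cardinality grows like $\|k\|=\prod_v k_v$. The root number $\varepsilon(\pi)$ is $\pm1$, and $L(1/2,\pi)$ vanishes when it is $-1$. The vanishing that is not explained by the sign is recorded by
\[\cE(k,\n)=\{\pi\in\cF(k,\n)\mid \varepsilon(\pi)=1,\ L(1/2,\pi)=0\}.\]
The density conjectures of Katz and Sarnak predict that $\cE(k,\n)$ has density zero in $\cF(k,\n)$; we refer to \cite{ks,ils}, and to \cite{bru} for weight two.

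The method of mollified moments gives a positive proportion of nonvanishing. For $F=\Q$, Iwaniec and Sarnak obtained one half of the forms with root number $1$, for large squarefree level and on average over the weight \cite{is}. Prime power levels are treated in \cite{bf}. For general $F$, Trotabas obtained a quarter of all forms of large prime level \cite{tro}. The best result in the weight aspect is due to Wei, Yang and Zhao \cite{wyz}, who obtain the proportion $1/5$ in level $\mathcal O_F$, and a little less than $1/10$ of all forms in a fixed prime level. For $F=\Q$ and level one, much more has recently been deduced from the structure of the Hecke algebra modulo $2$. Jin showed that $\cE(k,1)$ is empty (see \cite[\S1]{xue}), and Xue showed that a fixed quadratic twist has $O(k^{1/2})$ exceptions \cite{xue}. We know of no earlier proportion beyond one half for any $F\neq\Q$.

In this paper, we prove the conjecture in the weight aspect for all $F$ and all $\n$, and also in a tower of levels.

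\begin{theorem}\label{thm-weight}
Fix $F$ and $\n$. Then $|\cE(k,\n)|=o(\|k\|)$ as $\|k\|\to\infty$. Moreover,
\[|\cE(k,\n)|\ll_{F,\n}\frac{\|k\|}{\min_v k_v}.\]
\end{theorem}

\begin{theorem}\label{thm-level}
Fix $F$, $\n$ and $k$. Let $p\geq5$ be a prime which splits completely in $F$ and is prime to $\n$, and let $\p$ be a prime of $F$ above $p$. Then, as $n\to\infty$,
\[|\cE(k,\n\p^n)|\ll p^{n/2}.\]
\end{theorem}

The family in Theorem \ref{thm-level} has size of order $p^n$, and parallel weight two is allowed.

\begin{remark}
In parallel weight $k$, the bound of Theorem \ref{thm-weight} is $O(k^{d-1})$. This is sharp when $d=2$ and $\n=\mathcal O_F$. Indeed, let $k\equiv2\bmod4$. The $k/12+O(1)$ eigenforms of weight $k$ for $\mathrm{SL}_2(\Z)$ have vanishing central values. Their base changes to $F$ are distinct and have root number $1$, so they lie in $\cE(k,\mathcal O_F)$.
\end{remark}

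\begin{remark}
Let $\chi_1,\dots,\chi_J$ be any quadratic Hecke characters of $F$. The twists $\pi\otimes\chi_j$ have bounded level. Hence, outside a set of $\pi\in\cF(k,\n)$ obeying the bounds of Theorem \ref{thm-weight}, we have
\[L(1/2,\pi\otimes\chi_j)\neq0\iff\varepsilon(\pi\otimes\chi_j)=1\]
for all $j$ simultaneously.
\end{remark}

\begin{remark}
We obtain no lower bound for the nonzero values and no uniformity in $\n$. In particular, our results say nothing about Landau--Siegel zeros (cf. \cite{is}).
\end{remark}

Both theorems come from the following result and its proof.

\begin{theorem}\label{thm-sigma}
Fix $F$, $\n$, a nonempty set $\Sigma$ of infinite places, and the weights $k_v$ for $v\notin\Sigma$. Then
\[|\cE(k,\n)|\ll\frac{\prod_{v\in\Sigma}k_v}{\min_{v\in\Sigma}k_v}.\]
\end{theorem}

The proof is organized as follows. In Section \ref{vectors} we show that a nonordinary Banach representation of $\PGL_2(\Q_p)$ has at most one line of vectors fixed by a nonsplit torus for each sign of the normalizer. In Section \ref{periods} we combine this with Waldspurger's theorem to show that $L(1/2,\pi)=0$ is essentially a Zariski closed condition on the $p$-adic Hecke algebra. By Section \ref{iwasawa}, such a condition has a density. This density has bounded denominator, and it is unchanged by a quadratic twist ramified at $p$. In Section \ref{moments} we show that few forms vanish for many quadratic twists at once. In Section \ref{proofs} we apply these results at infinitely many primes. At one fixed prime, they show that the densities of vanishing of the twists have a finite sum. At the conductor of each twist, they show that these densities are all equal. Hence they are zero.

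Iwasawa modules are used to bound multiplicities of automorphic forms in \cite{har,ce,mar,fu}, and our error terms come from these papers. Changing the prime in order to move through a family of modular forms is familiar from \cite{kw}.

\section{Representations and completed cohomology}\label{prelim}

We fix $F$, $\n$, $\Sigma$ and the weights outside $\Sigma$, and put $r=|\Sigma|$. From now on $k$ ranges over the weights with these fixed components. We write
\[\Delta(k)=\prod_{v\in\Sigma}(k_v-1),\qquad \Delta'(k)=\Delta(k)/\min_{v\in\Sigma}k_v.\]
A rational prime $p$ is called good if $p\geq5$, $p$ splits completely in $F$, and $p$ is prime to $\n$.

\subsection{Representations of $\PGL_2(\Q_p)$}
Let $p\geq5$, $G=\PGL_2(\Q_p)$ and $K=\PGL_2(\Z_p)$. Let $K_m$ be the principal congruence subgroup of level $p^m$, let $B$ be the upper triangular subgroup, and let $U$ be its unipotent radical. We take coefficients in a sufficiently large finite extension $E$ of $\Q_p$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. Banach representations are unitary. We write $\Ind\xi$ for the smooth induction of a character $\xi:B\to\mathbb F^\times$, and put $\Sp=(\Ind\mathbf 1)/\mathbf 1$. Let $\alpha$ be the character of $B$ sending $\diag(a,1)$ to $a|a|\bmod p$.

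We need three results of Pa\v{s}k\=unas \cite[Theorems 1.1, 1.5, 1.10, and \S1.1]{pas}.
\begin{enumerate}
\item[(P1)] The category of locally admissible representations of $G$ on torsion $\mathcal O$-modules is a product of blocks. The centre $R$ of a block is a deformation ring of two dimensional pseudocharacters of $\mathrm{Gal}(\overline\Q_p/\Q_p)$. The block is anti-equivalent to the category of compact modules over a finite $R$-algebra. In particular, an admissible representation killed by the maximal ideal of $R$ has finite length.
\item[(P2)] Suppose $x:R\to\mathcal O$ corresponds to an absolutely irreducible Galois representation over $E$. There is an absolutely irreducible nonordinary admissible Banach representation $\Pi_x$ such that every admissible Banach representation in the block on which $R$ acts by $x$ is a finite direct sum of copies of $\Pi_x$.
\item[(P3)] The semisimplified reduction of $\Pi_x$ is either absolutely irreducible supersingular, or of the form $(\Ind\xi)^{\rm ss}\oplus(\Ind\xi^{-1}\alpha)^{\rm ss}$.
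\end{enumerate}

\subsection{Hecke functions}\label{hecke}
Let $p$ be good and fix an isomorphism $\mathbb C\cong\overline\Q_p$. It attaches to each infinite place $v$ a prime $\p_v$ above $p$. Let $\lambda_\pi(\m)$ denote the unitarily normalized Hecke eigenvalues of $\pi$. Consider the set of all newforms, of all weights, and all one dimensional automorphic representations of $\PGL_2(\mathbb A_F)$, which are unramified outside $\n p$. On this set we have the $\overline\Z_p$-valued functions $\pi\mapsto\Nm\fl^{1/2}\lambda_\pi(\fl)$, for primes $\fl\nmid\n p$. Let $\TT=\TT(\n)$ be the closure, under pointwise convergence, of the $\Z_p$-algebra that they generate. This is a compact ring.

Two operations preserve these rings, as one checks on the generators. If $\chi$ is a quadratic character of prime conductor $\q\nmid\n p$ and $t\in\TT(\n\q^2)$, then $\pi\mapsto t(\pi\otimes\chi)$ lies in $\TT(\n)$. If $F'/F$ is a totally real quadratic extension in which $p$ splits completely and $t\in\TT(\n\mathcal O_{F'})$, then $\pi\mapsto t(\pi_{F'})$ lies in $\TT(\n)$.

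We say that a newform is locally irreducible if its $p$-adic Galois representation is absolutely irreducible at $\p_v$ for every $v\in\Sigma$. This property is preserved by twisting.

\subsection{Completed cohomology}
Let $e\in\{0,1\}$ have the parity of $d$. Let $D$ be a quaternion algebra over $F$ which is split at all finite places and at exactly $e$ infinite places. Let $\widetilde H$ be the completed cohomology of degree $e$ of $D^\times/F^\times$, with coefficients in $\Q_p$ and tame level $U_0(\n)$ \cite{eme}. For $e=0$ it consists of the continuous functions on
\[D^\times\backslash D_f^\times/\mathbb A_{F,f}^\times U_0(\n).\]
The ring $\TT$ acts on the cohomology of each finite level, and hence on $\widetilde H$. For $F=\Q$ we use here the compactified modular curves. They have the same completed $H^1$ as the open ones, since the ramification indices of the cusps become divisible by every power of $p$.

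Put $\sigma_{k_v}=\mathrm{Sym}^{k_v-2}\otimes\det^{1-k_v/2}$ and $\sigma_k=\bigotimes_{v\in\Sigma}\sigma_{k_v}$. Then
\[H=\Hom_{\prod_{v\notin\Sigma}K}\Big(\bigotimes_{v\notin\Sigma}\sigma_{k_v},\widetilde H\Big)\]
is an admissible Banach representation of $G^\Sigma$. For an open subgroup $K'\subset K^\Sigma$, put $U'=U_0(\n)K'\prod_{v\notin\Sigma}K$. We have
\begin{equation}\label{classical}
\Hom_{K'}(\sigma_k,H)\otimes\overline\Q_p\cong\bigoplus_\pi\big(\pi_f^{U'}\big)^{2^e}\oplus(\text{a noncuspidal part}),
\end{equation}
where $\pi$ runs over the newforms of weight $k$ and $\TT$ acts on each of their summands by evaluation. The noncuspidal part has dimension bounded independently of $k$. Indeed, by Emerton's spectral sequence \cite[\S2.2]{eme}, the left side is the cohomology of level $U'$ with coefficients of weight $k$. For $e=1$ this uses that the completed $H^0$ is smooth and finite dimensional, together with Whitehead's lemmas.

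When $e=0$ we also use Pan's local-global compatibility theorem \cite[\S3.5]{pan}. It says that, for each $v$, the action on $\widetilde H\otimes E$ of the centres $R$ in (P1) agrees with their action through the Hecke algebra, given by restricting its Galois pseudocharacter to $\p_v$ (with a fixed twist). The residual representation is allowed to be reducible.

\section{Invariant vectors for a nonsplit torus}\label{vectors}

Let $\delta\in\Z_p$ be a nonsquare unit or a uniformizer. Let $T\cong\Q_p(\sqrt\delta)^\times/\Q_p^\times$ be the subgroup of $G$ given by the matrices $\left(\begin{smallmatrix}a&b\\ \delta b&a\end{smallmatrix}\right)$. The involution $w=\diag(1,-1)$ acts on $T$ by inversion. For a representation $V$ we write $V^{T,\pm}$ for the eigenspaces of $w$ on $V^T$, and we call the eigenvalue the sign.

The group $T$ is the product of $\Z_p$ and a finite group of order prime to $p$. Hence, for a smooth representation $V$ over $\mathbb F$, the group $H^1(T,V)$ is naturally the space of coinvariants $V_T$, with the action of $w$ multiplied by $-1$.

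We find the fixed vectors one orbit at a time in an induced model, keeping track of the sign. For complex representations of the quaternion division algebra such a computation is made in \cite{ap}. In characteristic $p$, restriction to $T$ has been studied by Morra and by Chen and Wang (see \cite[\S1]{cw}). The total dimension two in Proposition \ref{modp} is contained in \cite[Theorem A]{cw}, and Banach representations are treated there under a nonexceptionality condition. We need the signs, and also the exceptional case. Proposition \ref{banach} may be compared with the sign decomposition of local Galois cohomology in \cite{bkno}.

\subsection{Representations modulo $p$}
We have $G=BT$ and $B\cap T=1$. Thus
\begin{equation}\label{ps}
(\Ind\xi)^T\text{ is a line of sign }\xi(w),\qquad H^1(T,\Ind\xi)=0.
\end{equation}
It follows that $\Sp^T\cong H^1(T,\mathbb F)$ is a line of sign $-1$, and that the twists of $\Sp$ have finite dimensional spaces of $T$-fixed vectors.

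\begin{proposition}\label{modp}
If $\tau$ is absolutely irreducible supersingular, then $\tau^{T,+}$ and $\tau^{T,-}$ are one dimensional. Consequently, $V^T$ is finite dimensional for every smooth representation $V$ of finite length over $\mathbb F$.
\end{proposition}

\begin{proof}
By \cite{bl,bre}, there is an irreducible representation $\sigma$ of $\PGL_2(\mathbb F_p)$ and an exact sequence
\[0\to\ind_K^G\sigma\xrightarrow{\ \Psi\ }\ind_K^G\sigma\to\tau\to0,\]
where $\Psi$ is the standard Hecke operator. Write $\ind_K^G\sigma=\bigoplus_x\sigma_x$, the sum being over the vertices of the tree. If $y$ is a neighbour of $x$, the pro-$p$ Iwahori subgroup of the edge $xy$ acts on $\sigma_x$ through a unipotent group $U_{xy}$ of order $p$. Its invariants and coinvariants are lines, and the component of $\Psi$ from $\sigma_x$ to $\sigma_y$ is
\[\sigma_x\twoheadrightarrow(\sigma_x)_{U_{xy}}\cong\sigma_y^{U_{yx}}\hookrightarrow\sigma_y.\]
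Since distinct Borel subgroups of $\PGL_2(\mathbb F_p)$ are opposite,
\begin{equation}\label{opposite}
\sigma_x^{U_{xy}}\to(\sigma_x)_{U_{xy'}}\text{ is bijective for }y\neq y'.
\end{equation}
For $y=y'$ this map is zero unless $\dim\sigma=1$.

The $T$-orbits of vertices are represented by the classes $x_n$, $n\geq0$, of the lattices $\Z_p+p^n\Z_p\sqrt\delta$. These are fixed by $w$. Let $T_n$ be the stabilizer of $x_n$ in $T$. If $T$ is ramified, put $x_{-1}=\sqrt\delta\,x_0$. Call $n$ regular if $n\geq1$ or $T$ is ramified. For regular $n$, the group $T_n$ maps onto $U_{x_nx_{n-1}}$ and permutes the other $p$ neighbours of $x_n$ transitively. If $T$ is unramified, then $T_0=T$ is transitive on all the neighbours of $x_0$.

By Mackey theory, the invariants and coinvariants of $T$ in $\ind_K^G\sigma$ are
\[A=\bigoplus_{n\geq0}A_n,\quad A_n=\sigma_{x_n}^{T_n},\qquad C=\bigoplus_{n\geq0}C_n,\quad C_n=(\sigma_{x_n})_{T_n}.\]
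For regular $n$, both $A_n$ and $C_n$ are lines. The operator $\Psi$ changes $n$ by $\pm1$, except for a component preserving $n=0$ when $T$ is ramified. We have an exact sequence
\[0\to A/\Psi A\to\tau^T\to\ker(\Psi|_C)\to0,\]
in which the last nonzero map reverses signs.

The components $A_n\to A_{n+1}$ are injective. This follows from (\ref{opposite}) for regular $n$, and otherwise from the injectivity of $\Psi$. Hence $A/\Psi A$ is a line, and $w$ acts on all of $A$ by a single sign.

The components $C_{n+1}\to C_n$ are surjective. This follows from (\ref{opposite}) for regular $n$, and otherwise from the fact that the lines $\sigma_{x_0}^{U_{x_0y}}$ span $\sigma_{x_0}$. Hence $w$ acts on all of $C$ by a single sign. For regular $n$ the component $C_n\to C_{n+1}$ is zero: if $\dim\sigma>1$ it factors through the map from invariants to coinvariants at $x_{n+1}$, and if $\dim\sigma=1$ it is a sum of $p$ equal terms. Now let $(c_n)\in\ker(\Psi|_C)$. If $T$ is ramified, then $c_n=0$ for $n\geq2$ and $c_1$ is determined by $c_0$. If $T$ is unramified, then $c_n=0$ for $n\geq3$, $c_2$ is determined by $c_0$, and $c_1$ lies in the kernel of $C_1\to C_0$. There are no other conditions, so $\ker(\Psi|_C)$ is a line in both cases.

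Finally, $A_1$ and $C_1$ are the two extreme weight spaces of $\sigma$. Their weights are mutually inverse, so $w$ acts on them by the same sign. The two lines therefore contribute opposite signs to $\tau^T$. The last assertion follows from the classification of irreducible representations \cite{bl,bre}.
\end{proof}

\subsection{Banach representations}

\begin{proposition}\label{banach}
For $\Pi=\Pi_x$ as in {\rm (P2)}, the spaces $\Pi^{T,+}$ and $\Pi^{T,-}$ have dimension at most one.
\end{proposition}

\begin{proof}
It is enough to prove the bound for the reduction $V$ of one invariant lattice. Note that $\alpha(w)=-1$. By (P3), (\ref{ps}) and Proposition \ref{modp}, we are done unless the constituents of $V$ are the twists of $\mathbf 1$, $\Sp$ and $\Ind\alpha$ by a character of $G$. If this character is nontrivial on $T$, it has no $T$-cohomology, and (\ref{ps}) again suffices. Otherwise we may twist $\Pi$ and assume that it is trivial.

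Since $\Pi$ is irreducible, we may choose the lattice so that $V$ has socle $\mathbf 1$. Dually, one takes the image of a nonzero map from the projective envelope of $\mathbf 1$; see \cite[\S4]{pas}. The fixed lines of the three constituents have signs $+,-,-$. Thus $\dim V^{T,+}\leq1$, and we must rule out $\dim V^{T,-}=2$.

In that case the connecting map $(V/\mathbf 1)^T\to H^1(T,\mathbb F)$ is zero, so the socle injects into $V_T$. Choose a $T$-invariant linear form $\ell$ on $V$ which is nonzero on the socle. Put $a_n=\diag(p^n,1)$, and let $\ell'$ be a limit point of the forms $\ell\circ a_n$ in the compact dual of $V$. Then $\ell'$ agrees with $\ell$ on the socle. It is $U$-invariant, because $V$ is smooth and
\[a_n^{-1}\begin{pmatrix}1&p^nb\\ \delta p^nb&1\end{pmatrix}a_n\longrightarrow\begin{pmatrix}1&b\\0&1\end{pmatrix}.\]
Hence the socle injects into $V_U$.

There is no $\mathbb F$-valued Haar measure on $U$, so $\Sp_U=0$ and $(\Ind\alpha)_U=\alpha$. Therefore $V_U$ is an extension of $\alpha$ by $\mathbf 1$, and the action of $w$ splits it. Frobenius reciprocity gives a map $V\to\Ind\mathbf 1$ which is nonzero on the socle, and hence injective. This is impossible, as $V$ has length three and $\Ind\mathbf 1$ has length two.
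\end{proof}

\subsection{Locally algebraic representations}\label{localg}
The space $\sigma_{k_v}^T$ is spanned by a power of the norm form, and it has sign $(-1)^{k_v/2-1}$. Just as in (\ref{ps}), a complex principal series with characters $\xi,\xi^{-1}$ has a line of $T$-fixed vectors, of sign $\xi(-1)$.

Let $p$ be good and let $s\in\{\pm1\}^\Sigma$. We denote by $\cA(\n,s)$ the set of newforms $\pi$, of any weight $k$ and any level $\n\prod_{v\in\Sigma}\p_v^{n_v}$, such that $\pi_{\p_v}^T\otimes\sigma_{k_v}^T$ is a line of sign $s_v$ for every $v\in\Sigma$. This set depends on $p$ and $T$.

\section{Toric periods in $p$-adic families}\label{periods}

We keep a good prime $p$, a torus $T$ and signs $s$.

\begin{proposition}\label{open}
Let $\pi_0\in\cA(\n,s)$ be locally irreducible with $L(1/2,\pi_0)\neq0$. There exists $t\in\TT$ such that $t(\pi_0)\neq0$, and such that $t(\pi)=0$ for every $\pi\in\cA(\n,s)$ with $L(1/2,\pi)=0$.
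\end{proposition}

We first assume that $d$ is even. Let $\cW\subset H$ be the space of $T^\Sigma$-fixed vectors with signs $s$. Let $\cN$ be the compact $\Z_p$-module dual to the unit ball of $\cW$. Each $\pi\in\cA(\n,s)$ gives a nonzero eigenvector $\varphi_\pi\in\cW\otimes\overline\Q_p$ for $\TT$. It is made from $\pi_{\p_v}^T\otimes\sigma_{k_v}^T$ for $v\in\Sigma$ and from the newvectors at the other finite places.

\begin{lemma}\label{finite}
The $\TT$-module $\cN$ is finitely generated. If $\pi_0\in\cA(\n,s)$ is locally irreducible, then its eigenspace in $\cW\otimes E$ is spanned by $\varphi_{\pi_0}$.
\end{lemma}

\begin{proof}
We may extend scalars to $\mathcal O$. Number the places in $\Sigma$ as $1,\dots,r$. By admissibility, only finitely many blocks of each factor of $G^\Sigma$ occur in $H$. Let $Z$ be the completed tensor product over these factors of the products of the corresponding centres. Let $V$ be the subspace killed by the radical of $Z$ in the reduction of the unit ball of $H\otimes E$. Let $V_j$ be the space of vectors in $V$ fixed by the first $j$ copies of $T$.

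We claim that $V_j$ is an admissible representation of the last $r-j$ factors. This is true for $j=0$. Suppose it is true for $j-1$. The invariants in $V_{j-1}$ of an open subgroup of the last $r-j$ factors form an admissible representation of the $j$-th factor. It has finite length by (P1), so its $T$-fixed vectors are finite dimensional by Proposition \ref{modp}. This proves the claim.

In particular $V_r$ is finite dimensional. The quotient of $\cN\otimes\mathcal O$ by the radical of $Z$ is dual to a subspace of $V_r$. By the topological Nakayama lemma, $\cN\otimes\mathcal O$ is finite over $Z$. By Pan's theorem $Z$ acts through $\TT\otimes\mathcal O$, and the first assertion follows.

Let $k_j$ and $n_j$ be the weight and the conductor exponent of $\pi_0$ at the $j$-th place. For the $j$-th factor consider the two functors
\[Y\mapsto Y^{T,s_j},\qquad Y\mapsto\Hom_{U_0(p^{n_j})}(\sigma_{k_j},Y).\]
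Start with the $\pi_0$-eigenspace in $H\otimes E$. Apply the first functor at the places $1,\dots,j$ and the second at the other places, and let $m_j$ be the dimension of the result. Then $m_0=1$ by (\ref{classical}) and strong multiplicity one. Also $m_j\geq1$ for all $j$, since $\pi_0\in\cA(\n,s)$.

If we apply these functors at every place except $j$, we obtain a Banach representation $Y_j$ of the $j$-th factor. It is admissible by the claim for $V_{j-1}$. By Pan's theorem, the centre acts on it through a point $x$ as in (P2). So $Y_j\cong\Pi_x^{\oplus a}$ for some $a$. Now $m_{j-1}$ is a positive multiple of $a$, and $m_j\leq a$ by Proposition \ref{banach}. Therefore $m_r\leq m_0=1$.
\end{proof}

We shall use the theorem of Friedberg and Hoffstein \cite[Theorem B]{fh}: if one quadratic twist of $\pi_0$ with prescribed components at finitely many places has root number $1$, then infinitely many such twists have nonzero central value. We also use Waldspurger's theorem \cite{wal}. Let $M\subset D$ be a quadratic extension of $F$ with character $\omega_M$. The period over $M^\times\mathbb A_F^\times\backslash\mathbb A_M^\times$ is nonzero on the transfer $\pi^D$ of $\pi$ if and only if
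\[L(1/2,\pi)L(1/2,\pi\otimes\omega_M)\neq0\]
and each local component of $\pi^D$ has a nonzero linear form invariant under the torus.

\begin{proof}[Proof of Proposition \ref{open}]
Let $d$ be even. Consider the totally imaginary quadratic extensions $M/F$ which are split at the primes dividing $\n$, equal to $\Q_p(\sqrt\delta)$ at $\p_v$ for $v\in\Sigma$, and inert at the other primes above $p$. They embed in $D$, and every local component of $\pi_0^D$ has an invariant linear form. By the theorem of Tunnell and Saito \cite{tun,sai}, the product $\varepsilon(\pi_0)\varepsilon(\pi_0\otimes\omega_M)$ is the product of the local signs of $D$, which is $1$. So we can choose $M$ with $L(1/2,\pi_0\otimes\omega_M)\neq0$. Choose the splittings of $D$ above $p$ so that the torus of $M$ is $T$ at $\p_v$ for $v\in\Sigma$, and lies in $K$ for $v\notin\Sigma$.

The period is nonzero on $\pi_0^D$ and is a product of local linear forms. Above $p$ and $\infty$ the torus is compact, so its fixed vectors are test vectors. At the other places the translates of the newvector span the representation. Hence there is $g\in D_f^\times$, trivial above $p$, which takes the newvectors to test vectors.

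Let $u$ be a nonzero torus-fixed vector in $\bigotimes_{v\notin\Sigma}\sigma_{k_v}$. For $\varphi\in\cW$ define
\[z(\varphi)=\int_{M^\times\mathbb A_{F,f}^\times\backslash\mathbb A_{M,f}^\times}\varphi(u)(hg)\,dh.\]
The integrand is invariant under an open subgroup independent of $\varphi$, so this is a fixed finite sum. After scaling, $z\in\cN$.

Let $\pi\in\cA(\n,s)$. The function $\varphi_\pi(u)$ has the form $x\mapsto\langle f(x),x_pu_k\rangle$, where $f$ is an algebraic modular form and $u_k\in\bigotimes_{v\mid\infty}\sigma_{k_v}$ is fixed by the algebraic torus. The corresponding complex automorphic form is $x\mapsto\langle f(x_f),x_\infty u_k\rangle$. Hence $z(\varphi_\pi)$ is, up to a nonzero constant, the period of a vector in $\pi^D$. In particular, $z(\varphi_{\pi_0})\neq0$, and $z(\varphi_\pi)=0$ whenever $L(1/2,\pi)=0$.

Regard $E$ as a $\TT$-module through $\pi_0$. As $\cN$ is finitely generated, every $\TT$-linear map $\cN\to E$ is continuous, and so it is given by an eigenvector in $\cW\otimes E$. By Lemma \ref{finite}, no nonzero such map kills $z$. By Nakayama's lemma there is $t\in\TT$ with $t(\pi_0)\neq0$ and $t\cN\subset\TT z$. If $L(1/2,\pi)=0$, then $\varphi_\pi$ kills $\TT z$ and hence $t\cN$. Thus $t(\pi)\varphi_\pi=0$, and $t(\pi)=0$.

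Now let $d$ be odd. Choose a totally real quadratic extension $F'/F$, split at the primes dividing $\n p$, with $L(1/2,\pi_0\otimes\omega_{F'})\neq0$. Replace $\Sigma$ by the set of places above it. Base change maps $\cA(\n,s)$ into the corresponding set for $F'$ and preserves local irreducibility. Moreover,
\[L(1/2,\pi_{F'})=L(1/2,\pi)L(1/2,\pi\otimes\omega_{F'}).\]
Apply the even case to $(\pi_0)_{F'}$, and pull back the resulting function as in Section \ref{hecke}.
\end{proof}

\section{Counting newforms: Closed conditions}\label{iwasawa}

Fix a sign $\varepsilon_\fl$ for each prime $\fl\mid\n$. Let $\cF(k)$ be the set of $\pi\in\cF(k,\n)$ with these local root numbers. All its members have root number
\[\varepsilon(k)=\prod_{v\mid\infty}(-1)^{k_v/2}\prod_{\fl\mid\n}\varepsilon_\fl.\]
Let $p$ be good and put $\rho=|\PGL_2(\mathbb F_p)|^r$. For an ideal $I\subset\TT$, we write $I(\pi)=0$ if all its elements vanish at $\pi$.

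\begin{proposition}\label{count}
For each ideal $I\subset\TT$ there is $\beta(I)\geq0$, with $2\rho\beta(I)\in\Z$, such that
\[|\{\pi\in\cF(k)\mid I(\pi\otimes\chi)=0\}|=\beta(I)\Delta(k)+O(\Delta'(k)).\]
Here $\chi$ is either trivial, or a quadratic Hecke character of conductor $\p_v$, $v\in\Sigma$, which is trivial at the primes dividing $\n$. The number $\beta(I)$ does not depend on $\chi$.
\end{proposition}

\begin{proof}
Let $H_I\subset H$ be the closed subspace of vectors which are killed by $I$ and which, for each $\fl\mid\n$, are killed by both trace maps to level $\n/\fl$ and have Atkin--Lehner eigenvalue $\varepsilon_\fl$. Its dual $\cM_I$ is finitely generated over $\Lambda=\Z_p[[K^\Sigma]][1/p]$. Let $\sigma$ be the twist of $\sigma_k$ by the character $\chi\circ\det$ of $K^\Sigma$. By (\ref{classical}), the cardinality in question is
\[2^{-e}\dim(\cM_I\otimes\sigma)_{K^\Sigma}+O(1).\]

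The ring $\Lambda_1=\Z_p[[K_1^\Sigma]][1/p]$ is a Noetherian domain, and $\Lambda$ is a crossed product of it by a group of order $\rho$. Inverting the nonzero elements of $\Lambda_1$ turns $\Lambda$ into a ring $Q$ of dimension $\rho$ over a skew field. The group $K^\Sigma$ has no nontrivial finite normal subgroup, so $\Lambda$ is prime by the theorem of Ardakov and Brown \cite{ab}. Hence $Q$ is simple Artinian, and a finitely generated $Q$-module is determined by its dimension.

Let $a$ be the rank of $\cM_I$ over $\Lambda_1$. Then $Q\otimes_\Lambda\cM_I^{\oplus\rho}\cong Q^{\oplus a}$. Clearing denominators, we get $\Lambda$-linear maps
\[\Lambda^{\oplus a}\to\cM_I^{\oplus\rho},\qquad\cM_I^{\oplus\rho}\to\Lambda^{\oplus a},\]
whose cokernels are torsion over $\Lambda_1$.

The group $K_1$ is isomorphic to the first congruence subgroup of $\mathrm{SL}_2(\Z_p)$. By Fu's theorem \cite[\S1]{fu}, every finitely generated torsion $\Lambda_1$-module $\mathcal C$ satisfies
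\[\dim(\mathcal C\otimes\sigma_k)_{K_1^\Sigma}\ll\Delta'(k).\]
The representations $\sigma$ and $\sigma_k$ agree on $K_1^\Sigma$, and taking coinvariants is right exact. The two maps therefore give
\[\rho\dim(\cM_I\otimes\sigma)_{K^\Sigma}=a\Delta(k)+O(\Delta'(k)).\]
We take $\beta(I)=a/(2^e\rho)$.
\end{proof}

\begin{lemma}\label{ordinary}
All but $O(\Delta'(k))$ members of $\cF(k)$ are locally irreducible.
\end{lemma}

\begin{proof}
The Galois representation of $\pi\in\cF(k)$ is crystalline at $\p_v$, and its Frobenius polynomial is the Hecke polynomial \cite{ski}. If it is reducible there, then $\pi$ is ordinary at $\p_v$. That is, the integrally normalized operator $U_{\p_v}$ has a unit eigenvalue on the Iwahori fixed vectors.

We now follow Hida \cite{hid}. The matrix $\diag(p,1)$ has rank one on $\mathrm{Sym}^{k_v-2}\mathbb F_p^2$. So, on the mod $p$ cohomology of Iwahori level, $U_{\p_v}$ factors through the cohomology of a local system of rank $O(\Delta(k)/k_v)$ on a fixed space. This bounds the number of its unit eigenvalues.
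\end{proof}

\section{Counting newforms: Quadratic twists}\label{moments}

We call a quadratic Hecke character $\chi$ auxiliary if its conductor is an odd prime $\q$ and its components at the places dividing $\n\infty$ are trivial. Then $\chi_\q(-1)=1$ by the product formula. For $\pi\in\cF(k)$, the twist $\pi\otimes\chi$ has level $\n\q^2$ and root number $\varepsilon(k)$. Fix a nonzero smooth function $W\geq0$ supported in $[1,2]^\Sigma$. We write $W(k/X)$ for its value at $(k_v/X)_{v\in\Sigma}$.

\begin{proposition}\label{twists}
There is a constant $b$ such that, for all $J$ and all distinct auxiliary characters $\chi_1,\dots,\chi_J$,
\[\limsup_{X\to\infty}\frac1{X^{2r}}\sum_{\varepsilon(k)=1}W(k/X)\,\big|\{\pi\in\cF(k)\mid L(1/2,\pi\otimes\chi_j)=0\text{ for all }j\}\big|\leq\frac bJ.\]
\end{proposition}

We prove this by mollified moments. The value of $b$ is of no importance, so a very short mollifier will do.

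\subsection{Averages of Hecke eigenvalues}
All ideals $\m$ below are prime to $\n$. Put $\nu(\m)=\Nm\m^{-1/2}$ if $\m$ is a square, and $\nu(\m)=0$ otherwise. Let $\eta>0$ be sufficiently small in terms of $r$.

\begin{lemma}\label{trace}
There is a constant $c_0$ with the following property. Let $\Phi$ be a smooth function supported in $[X,2X]^\Sigma$ with $\partial^j\Phi\ll_jX^{-|j|}$ for all $j$. For $\kappa\in\{0,1\}$ and $\Nm\m\leq X^{(2-\kappa)r+\eta}$ we have
\[\sum_k\Phi(k)\varepsilon(k)^\kappa\Big(\sum_{\pi\in\cF(k)}\lambda_\pi(\m)-c_0\Delta(k)\nu(\m)\Big)\ll R_\kappa(\m),\]
where $R_\kappa(\m)\geq0$ is independent of $\Phi$ and, summing over this range,
\[\sum_\m\Nm\m^{-1/2}R_\kappa(\m)\ll X^{2r-1/4}.\]
\end{lemma}

\begin{proof}
Suppose $\fl^a\parallel\n$. Let $e_j$ be the idempotent of $U_0(\fl^j)$, with $e_j=0$ for $j<0$, and let $w_j$ be the Atkin--Lehner element. By the theory of oldforms, the trace of
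\[\tfrac12(e_a-2e_{a-1}+e_{a-2})+\tfrac12\varepsilon_\fl(w_ae_a-w_{a-2}e_{a-2})\]
on a generic representation is $1$ if it has conductor $\fl^a$ and root number $\varepsilon_\fl$, and is $0$ otherwise. Insert these functions and the Hecke operator of index $\m$ in the trace formula for $D^\times/F^\times$ (see \cite{art}). For $F\neq\Q$ the quotient is compact, and for large $X$ we get
\begin{equation}\label{tf}
\sum_{\pi\in\cF(k)}\lambda_\pi(\m)=c_0\Delta(k)\nu(\m)+\frac1{\Nm\m^{1/2}}\sum_\gamma c(\gamma,\m)\prod_{v\mid\infty}\frac{\sin((k_v-1)\theta_v)}{\sin\theta_v}.
\end{equation}
Here $\gamma$ runs over the nontrivial classes which are elliptic at all infinite places, with angles $\theta_v\in(0,\pi/2]$. The coefficient $c(\gamma,\m)$ is independent of $k$.

By finiteness of the class group, each contributing class has a representative with trace $x\in\mathcal O_F$ and norm $n$ satisfying $(n)=\m\mathfrak c$, where $\mathfrak c$ lies in a fixed finite set of integral ideals. The pair $(x,n)$ determines $\gamma$, and determines $\m$ up to $O(1)$ choices. The integer $y=4n-x^2$ is totally positive, and $\sin^2\theta_v=y_v/4n_v$. The coefficient $c(\gamma,\m)$ is the volume of a centralizer times a finite orbital integral. The usual bounds for class numbers of quadratic orders and for orbital integrals give
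\[c(\gamma,\m)\ll\Nm(y)^{1/2+\eta}.\]
For given $\m$ there are $O(\Nm\m^{1/2})$ classes, and $\sin\theta_v\gg\Nm\m^{-1/2}$. The factors with $v\notin\Sigma$ in (\ref{tf}) are bounded.

Let $\kappa=0$. By Poisson summation in $k$, a class contributes negligibly unless $\theta_v\leq X^{-1+\eta}$ for all $v\in\Sigma$. In that case $1\leq\Nm(y)\ll\Nm\m\,X^{-2r+2r\eta}$, so
\[\Nm(y)\ll X^{O(\eta)},\qquad\Nm\m\gg X^{2r-O(\eta)}.\]
Multiply $\gamma$ by a unit so that all $y_v$ have the same order of magnitude. There are then $X^{O(\eta)}$ choices of $y$. For each of them, $\prod_v(x_v^2+y_v)\ll X^{2r+\eta}$ gives $\prod_v\max(1,|x_v|)\ll X^{r+\eta}$. Counting in dyadic boxes, we find $O(X^{r+2\eta})$ choices of $x$. The sum over $k$ is trivially $O(X^{2r})$, and each pair $(\gamma,\m)$ carries the factor $\Nm\m^{-1}c(\gamma,\m)$. The total is $O(X^{r+O(\eta)})$.

Let $\kappa=1$. Now a class contributes negligibly unless $\pi/2-\theta_v\leq X^{-1+\eta}$ for all $v\in\Sigma$. Then $\Nm(x)^2\ll\Nm\m\,X^{-2r+2r\eta}=o(1)$, so $x=0$. This leaves $O(1)$ classes for each $\m$, and for these the sum over $k$ is $O(X^r)$. The total is
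\[\ll X^r\sum_{\Nm\m\leq X^{r+\eta}}\Nm\m^{-1/2+\eta}\ll X^{3r/2+O(\eta)}.\]

For $F=\Q$ we use the Eichler--Selberg formula with Atkin--Lehner operators \cite{sz}. It adds to (\ref{tf}), for $\m=(m)$, a term which is $O\big(\sum(m_1/m_2)^{(k-1)/2}\big)$, the sum being over $m=m_1m_2$ with $m_1\leq m_2$. Its total contribution is
\[\ll X\sum_{m_2\leq2X^{1+\eta/2}}\frac1{m_2}\Big(1+\frac{m_2}X\Big)\ll X^{1+\eta}.\qedhere\]
\end{proof}

\subsection{Mollified moments}
We use smooth cutoffs in the manner of \cite[Appendix D]{gt}. Fix an even real smooth function $g$ supported in $[-1,1]$ with $g(0)=\int g=1$. Put
\[\hat g(Z)=\int g(x)e^{Zx}dx,\qquad\cL=\frac{\eta}{10}\log X.\]
Let $L^\n$ denote the finite $L$-function without its factors at $\n$, and write $L^\n(s,\pi)^{-1}=\sum\mu_\pi(\m)\Nm\m^{-s}$. For auxiliary $\chi$ define the real number
\[Y_\chi(\pi)=L^\n(1/2,\pi\otimes\chi)\sum_\m\frac{\mu_\pi(\m)\chi(\m)}{\Nm\m^{1/2}}\,g\Big(\frac{\log\Nm\m}{\cL}\Big).\]
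For a function $Y$ of $\pi$, put
\[\langle Y\rangle=\sum_{\varepsilon(k)=1}W(k/X)\sum_{\pi\in\cF(k)}Y(\pi),\qquad\Omega=\frac{c_0}2\sum_kW(k/X)\Delta(k).\]
Then $\Omega\ll X^{2r}$. Lemma \ref{trace} with $\m=\mathcal O_F$ gives $\langle1\rangle=\Omega+o(X^{2r})$.

\begin{lemma}\label{moment}
There is a constant $b_0$, independent of the characters, such that for auxiliary $\chi\neq\chi'$ we have, with errors $o(X^{2r})$,
\[\langle Y_\chi\rangle=\Omega,\qquad\langle Y_\chi Y_{\chi'}\rangle=\Omega,\qquad\langle Y_\chi^2\rangle=b_0\Omega.\]
\end{lemma}

\begin{proof}
The product $L_\n(s)$ of the Euler factors at $\n$ is the same for all the forms $\pi\otimes\chi$. The ratio of the completed $L$-function to $L^\n$ at $1/2+s$, normalized to be $1$ at $s=0$, is
\[\gamma_{k,\chi}(s)=C_\chi^s\,\frac{L_\n(1/2+s)}{L_\n(1/2)}\prod_{v\mid\infty}\frac{\Gamma(k_v/2+s)}{\Gamma(k_v/2)},\]
with $C_\chi>0$ constant. The function $e^{s^2}\hat g(\cL s)$ is even, entire, and equal to $1$ at $0$. So for $\varepsilon(k)=1$ the functional equation gives
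\begin{equation}\label{afe}
L^\n(1/2,\pi\otimes\chi)=\frac2{2\pi i}\int_{(2)}L^\n(1/2+s,\pi\otimes\chi)\gamma_{k,\chi}(s)e^{s^2}\hat g(\cL s)\frac{ds}s.
\end{equation}
The product of two twists always has root number $1$. It therefore satisfies the analogue of (\ref{afe}), with $\gamma_{k,\chi}\gamma_{k,\chi'}$, for every $k$. Since $Y_\chi=0$ when $\varepsilon(k)=-1$, we compute the second moments by summing over all $k$. In the first moment we insert $(1+\varepsilon(k))/2$.

On a fixed vertical strip in $\operatorname{Re}s\geq0$, Stirling's formula gives
\[\gamma_{k,\chi}(s)\ll X^{r\operatorname{Re}s}e^{O(|\operatorname{Im}s|)}.\]
This holds even for complex $k_v$, $v\in\Sigma$, within $X/2$ of $[X,2X]$. Expand the Dirichlet series. Moving the contour to the right, we may truncate them at norm $X^{r+\eta/5}$ for the first moment and $X^{2r+\eta/5}$ for the second. Moving it to $\operatorname{Re}s=1/\cL$ and using Cauchy's estimates in $k$, we see that the weight of each term, multiplied by $W(k/X)$, satisfies the hypothesis on $\Phi$ uniformly. Multiply by the mollifiers and apply the Hecke relations. The coefficient of $\lambda_\pi(\m)\Nm\m^{-1/2}$ is a combination of such weights of total size $X^{o(1)}$, and $\m$ is in the range of Lemma \ref{trace}. Hence, with error $o(X^{2r})$, we may replace $\sum_\pi\lambda_\pi(\m)$ by $c_0\Delta(k)\nu(\m)$ and then restore the tails.

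Let $\lambda(\fl)$ be independent random variables with the Plancherel distributions on $[-2,2]$, and define $\lambda(\m)$ by the Hecke relations. Then $\nu(\m)$ is the expectation of $\lambda(\m)$ \cite{ser}. By Mellin inversion, the mollifier is
\[\frac1{2\pi i}\int\frac{\hat g(Z)\,dZ}{L^\n(1/2+Z/\cL,\pi\otimes\chi)}.\]
So we need the expectation of
\[\frac{L^\n(1/2+s,\lambda\chi)\,L^\n(1/2+s',\lambda\chi')}{L^\n(1/2+z,\lambda\chi)\,L^\n(1/2+z',\lambda\chi')}.\]
Put $x=\Nm\fl^{-1}$. The variable $\lambda(\fl)$ has mean $0$ and mean square $1+x$. For all but finitely many $\fl$, and for nonnegative real parts, the local expectation is therefore
\[1+x\big[x^{2z}-x^{s+z}+x^{2z'}-x^{s'+z'}+\chi\chi'(\fl)(x^s-x^z)(x^{s'}-x^{z'})\big]+O(x^{3/2}).\]
The expectation is thus equal to
\begin{equation}\label{ratio}
P\cdot\frac{\zeta_F(1+2z)\,\zeta_F(1+2z')}{\zeta_F(1+s+z)\,\zeta_F(1+s'+z')}\cdot\frac{L(1+s+s',\chi\chi')\,L(1+z+z',\chi\chi')}{L(1+s+z',\chi\chi')\,L(1+s'+z,\chi\chi')},
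\end{equation}
where $P$ is an Euler product which converges uniformly and is bounded for nonnegative real parts. Every factor of $P$ is $1$ at the origin. We take $s'=s$ for the second moments and $s'=z'$ for the first.

Write $(s,z,z')=(S,Z,Z')/\cL$, and move $S,Z,Z'$ to real part $1$. For $1\leq\operatorname{Re}Z\leq2$ and $\chi\neq\chi'$ we have
\[\zeta_F(1+Z/\cL)\ll\cL,\qquad\zeta_F(1+Z/\cL)^{-1}\ll|Z|^2/\cL,\qquad L(1+Z/\cL,\chi\chi')^{\pm1}\ll|Z|.\]
These follow from the behaviour at $1$ when $|Z|/\cL$ is small, and from the Euler products otherwise. Since $\hat g$ decays rapidly on vertical lines, we may pass to the limit under the integrals, uniformly in $k$.

Put $A=10r/\eta>1$. Then $\gamma_{k,\chi}(S/\cL)\to e^{AS}$, and $\zeta_F(1+2z)/\zeta_F(1+s+z)\to(S+Z)/2Z$. If $\chi\neq\chi'$, the last fraction in (\ref{ratio}) tends to $1$. We have
\[h(S):=\frac1{2\pi i}\int_{(1)}\hat g(Z)\frac{S+Z}{2Z}\,dZ=\frac12+\frac S4.\]
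The main terms of the first and the mixed moments are therefore
\[\Omega\cdot\frac2{2\pi i}\int_{(1)}e^{AS}\hat g(S)h(S)\frac{dS}S,\qquad2\Omega\cdot\frac2{2\pi i}\int_{(1)}e^{2AS}\hat g(S)h(S)^2\frac{dS}S.\]
Moving the contours to the left, we find that both equal $\Omega$. If $\chi=\chi'$, the last fraction in (\ref{ratio}) tends to
\[\frac{(S+Z)(S+Z')}{2S(Z+Z')}.\]
We then obtain $\Omega$ times a convergent integral which depends only on $g$ and $A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twists}]
Put $Y=J^{-1}\sum_jY_{\chi_j}$. By Lemma \ref{moment},
\[\langle(Y-1)^2\rangle=\frac{b_0-1}J\,\Omega+o(X^{2r}).\]
If all $J$ central values vanish at $\pi$, then $(Y(\pi)-1)^2=1$.
\end{proof}

\section{Central values}\label{proofs}

\subsection{The density of vanishing}
Fix the signs $\varepsilon_\fl$, and fix a class $\mathcal K$ of weights modulo $4$ on which $\varepsilon(k)=1$. For $k\in\mathcal K$ and $v\in\Sigma$ put $s_v=(-1)^{k_v/2-1}$. Let $p$ be any good prime and let $T$ be any of the tori in Section \ref{vectors}. By Section \ref{localg}, we have $\cF(k)\subset\cA(\n,s)$ for $k\in\mathcal K$.

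Let $\chi$ be trivial, or an auxiliary character which is trivial at the places above $p$. Define
\[I_\chi=\{t\in\TT\mid t(\pi)=0\text{ for all }\pi\in\cA(\n,s)\text{ with }L(1/2,\pi\otimes\chi)=0\}.\]
For locally irreducible $\pi\in\cA(\n,s)$ we have
\begin{equation}\label{closed}
L(1/2,\pi\otimes\chi)=0\iff I_\chi(\pi)=0.
\end{equation}
One implication is the definition. For the other, apply Proposition \ref{open} to $\pi\otimes\chi$. If $\chi\neq1$, this is done at level $\n\q^2$, and the function is pulled back as in Section \ref{hecke}.

Combining (\ref{closed}) with Proposition \ref{count} and Lemma \ref{ordinary}, we get, for any finite set $\mathcal X$ of such characters and for $k\in\mathcal K$,
\begin{equation}\label{density}
\big|\{\pi\in\cF(k)\mid L(1/2,\pi\otimes\chi)=0\text{ for all }\chi\in\mathcal X\}\big|=\beta_{\mathcal X}\Delta(k)+O(\Delta'(k)).
\end{equation}
Here $\beta_{\mathcal X}=\beta(\sum_{\chi\in\mathcal X}I_\chi)$, so that $2\rho\beta_{\mathcal X}\in\Z$.

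\subsection{Proofs of Theorem \ref{thm-sigma} and Theorem \ref{thm-weight}}
There are finitely many choices of the signs and of $\mathcal K$. By (\ref{density}), Theorem \ref{thm-sigma} follows if we show that $\beta_{\{1\}}=0$.

By Chebotarev's theorem, there are infinitely many good primes $q\neq p$ lying below a prime $\q=(y)$ with $y$ totally positive and $y\equiv1\bmod8p\n$. The character $\chi$ of $F(\sqrt y)/F$ has conductor $\q$. It is auxiliary and trivial above $p$. Let $\chi_1,\chi_2,\dots$ be distinct characters obtained in this way.

We claim that $\beta_{\{\chi\}}=\beta_{\{1\}}$ for each such $\chi$. To see this, we work at the good prime $q$ in place of $p$. Choose the isomorphism $\mathbb C\cong\overline\Q_q$ so that $\q$ corresponds to a place in $\Sigma$. Let $I'$ be the ideal $I_1$ formed at $q$. Let $\pi\in\cF(k)$ with $k\in\mathcal K$. Since $\chi_\q(-1)=1$, both $\pi$ and $\pi\otimes\chi$ belong to the set $\cA(\n,s)$ formed at $q$. If $\pi$ is locally irreducible at $q$, then (\ref{closed}) with the trivial character gives
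\[L(1/2,\pi)=0\iff I'(\pi)=0,\qquad L(1/2,\pi\otimes\chi)=0\iff I'(\pi\otimes\chi)=0.\]
By Proposition \ref{count} and Lemma \ref{ordinary} at $q$, each of these two central values vanishes for $\beta(I')\Delta(k)+O(\Delta'(k))$ forms $\pi$. Comparing with (\ref{density}) proves the claim.

Now return to $p$. Let $\mathcal X$ consist of $J$ of the characters $\chi_j$. Sum (\ref{density}) over $k\in\mathcal K$ against $W(k/X)$ and apply Proposition \ref{twists}. This gives $\beta_{\mathcal X}\leq b'/J$, with $b'$ independent of $\mathcal X$ and $J$. Fix $J>2\rho b'$. As $2\rho\beta_{\mathcal X}$ is an integer, we have $\beta_{\mathcal X}=0$ for every $\mathcal X$ of this size.

Let $n\geq J$, and count the pairs $(\pi,j)$ with $\pi\in\cF(k)$, $j\leq n$ and $L(1/2,\pi\otimes\chi_j)=0$. By the claim, there are $n\beta_{\{1\}}\Delta(k)+O_n(\Delta'(k))$ of them. On the other hand, all but $O_n(\Delta'(k))$ forms occur in fewer than $J$ pairs, and $|\cF(k)|=\beta(0)\Delta(k)+O(\Delta'(k))$. Letting $\min_{v\in\Sigma}k_v\to\infty$, we obtain
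\[n\beta_{\{1\}}\leq(J-1)\beta(0).\]
Since $n$ is arbitrary, $\beta_{\{1\}}=0$. This proves Theorem \ref{thm-sigma}.

The second assertion of Theorem \ref{thm-weight} is the case in which $\Sigma$ contains all the infinite places. For the first, note that any sequence of weights with $\|k\|\to\infty$ has a subsequence along which each $k_v$ is constant or tends to infinity. Apply Theorem \ref{thm-sigma} with $\Sigma$ the set of places of the second kind. \qed

\subsection{Proof of Theorem \ref{thm-level}}
Let $v$ be the infinite place with $\p_v=\p$. Take $\Sigma=\{v\}$, with the weights outside $\Sigma$ given by $k$. Let $n\geq3$. It suffices to count the forms $\pi\in\cE(k,\n\p^n)$ with given signs $\varepsilon_\fl$ at the primes dividing $\n$.

Let $\omega$ be the quadratic character attached to a nonsplit torus $T$. By \cite{tun}, the space $\pi_\p^T$ is a line if
\[\varepsilon(\pi_\p)\varepsilon(\pi_\p\otimes\omega)\omega(-1)=1.\]
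For the unramified torus, the left side is $(-1)^n$. For odd $n$ it takes opposite values for the two ramified tori, since their characters differ by the unramified quadratic character and a tame twist preserves the conductor. So $\pi_\p^T$ is a line for at least one of the three tori, and we may fix such a $T$.

By Prasad's theorem \cite[Theorem 4]{pra}, the element $w$ acts on this line by $\varepsilon(\pi_\p)$. Since $\varepsilon(\pi)=1$, we conclude that $\pi\in\cA(\n,s)$, where
\[s=\varepsilon(\pi_\p)(-1)^{k_v/2-1}=-\prod_{u\mid\infty,\ u\neq v}(-1)^{k_u/2}\prod_{\fl\mid\n}\varepsilon_\fl.\]
This is exactly the sign attached to the class $\mathcal K$ of weights with root number $1$ in level $\n$. For the corresponding ideal $I=I_1$, we have $I(\pi)=0$ by definition, and we have shown that $\beta(I)=0$. Thus the module $\cM_I$ in the proof of Proposition \ref{count} is torsion.

The reduction of a lattice in $\cM_I$ is then a torsion module over $\mathbb F_p[[K_1]]$. As $K_1$ has dimension three, its $K_m$-coinvariants have dimension $O(p^{2m})$ \cite{har,ce}. The group $K_1$ acts trivially on the reduction of $\sigma_{k_v}$, so
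\begin{equation}\label{harris}
\dim\Hom_{K_m}(\sigma_{k_v},H_I)\ll p^{2m}.
\end{equation}

Take $m=\lceil n/2\rceil$. In the Kirillov model of $\pi_\p$, the newvector is the characteristic function of $\Z_p^\times$. Its translate by $\diag(p^m,1)$ is the characteristic function of $p^{-m}\Z_p^\times$, and this is fixed by $K_m$. The translates of this function by $U\cap K$ span a space of $K_m$-fixed vectors of dimension $(p-1)p^{m-1}$. By (\ref{classical}), each of our forms contributes at least this much to (\ref{harris}). Their number is therefore $O(p^m)=O(p^{n/2})$. \qed

\end{document}
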